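\documentclass{amsart}

\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Cn}{\mathcal{C}_n}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mon}[1]{\langle #1\rangle}
\newcommand{\V}{V_{i\omega_1+\omega_j}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Fr}{\mathrm{Fr}}
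\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SP}{SP}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}

\title[Integral cohomology of configuration spaces of surfaces]{Integral cohomology of configuration spaces of closed orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pagaria described the rational cohomology of the unordered configuration spaces of a closed orientable surface by a series with coefficients in the Grothendieck ring of the symplectic group.
We find the corresponding series in every characteristic, and we determine the integral cohomology groups for every genus $g\geq 1$ and every number of points.
For odd $p$, the $p$-primary torsion is killed by $p$.
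When there are more than $g$ points, the exponent of the $2$-primary torsion is the largest power of $2$ not exceeding $g+1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed orientable surface of genus $g\geq1$. Its unordered configuration space
\[\Cn=\Cn(\Sigma_g)=\{I\subset\Sigma_g \mid |I|=n\}\]
is a classifying space for the braid group of $\Sigma_g$ on $n$ strands.
We determine the groups $H^k(\Cn;\Z)$ for all $g$, $n$ and $k$.

The rational Betti numbers are due to Drummond-Cole and Knudsen \cite{DCK}. Pagaria \cite{Pag} refined them by recording the weight filtration and the action of the symplectic group. With the abbreviations
\[a=tu,\quad b=s/t^2,\quad \eps=t^2u,\quad c=b\eps,\quad F=(1+c\eps)(1+ca^2),\]
his main theorem says that $Q_{g,0}=\sum[\gr^W_{i+2j}H^{i+j}(\Cn;\Q)]t^is^ju^n$ is equal to
\begin{multline}\label{eq:rational}
\frac1{1-u}\Bigl((1+ca^2)(1+\eps)+(1+c\eps)ba^{2g+2}\\
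+F\sum_{\substack{1\leq j\leq g\\ i\geq0}}[\V]a^{i+j}c^i\bigl(1+ba^{2(g-j+1)}\bigr)\Bigr).
\end{multline}

The Betti numbers modulo $2$ go back to B\"odigheimer, Cohen and Taylor \cite{BCT}.
Bianchi and Stavrou \cite{BS} computed the homology modulo an odd prime for surfaces with one boundary component, and Schiessl \cite{Sch} treated the sphere integrally.
For closed surfaces of positive genus, the results on odd torsion that we know of concern the torus.
Napolitano \cite{Nap} computed the cases $n\leq6$, and Chen and Zhang \cite{CZ} excluded $p$-torsion for $n\leq p$.
Idrissi and Roca i Lucio \cite{IR} excluded it for $n<2p$, and proved that $H_{2p-2}(\mathcal C_{2p}(\Sigma_1);\Z)$ has $p$-torsion exactly when $p\geq5$.

We start from Randal-Williams' presentation of the compactified configuration spaces as a derived quotient of the symmetric products \cite{RW}; see also the earlier work of Kallel \cite{Kal}.
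We show that this presentation is formal over $\Z$. This leads, as in \cite{Mar,BS}, to $\Tor$ groups over a divided power algebra.
We study them with tilting modules for $\SL$, which enter through Howe duality for the exterior algebra (compare \cite{McN}).
The main step is to split the Koszul complex of $H_1(\Sigma_g)$ into induced summands, which are easy, and one more summand, whose spectral sequence degenerates.

The model gives $H^\bullet(\Cn;\F_p)$ a filtration that is preserved by the mapping class group, and whose graded pieces are algebraic representations of $\mathrm{Sp}_{2g}$ over $\F_p$. We set
\[Q_{g,p}=\sum_{i,j,n}[\gr_jH^{i+j}(\Cn;\F_p)]t^is^ju^n .\]
We identify the Grothendieck rings in all characteristics by means of characters. Thus $[\V]$ is the class of a Weyl module, whose dimension is given in \cite[Lemma 3.10]{Pag}.

Our formula needs some notation. Let $\phi(\lambda)=a^{-\lambda}+ba^\lambda$ for $\lambda>0$, and $\phi(0)=0$. Let $\phi_q$ be the odd function on $\Z$ of period $2q$ that agrees with $\phi$ for $0\leq\lambda<q$. Put
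\[\Theta_j=\prod_{l\geq j}\frac{1+ba^{2p^l}}{1-b^2a^{2p^l}},\qquad
h_\lambda=a^\lambda\Bigl(\phi(\lambda)+\sum_{j\geq1}(\Theta_j-\Theta_{j+1})\phi_{p^j}(\lambda)\Bigr).\]
For odd $p$, let $\cP$ be the set of partitions whose parts are numbers $2p^j-1$ ($j\geq0$), each used at most once, and numbers $p^j-1$ ($j\geq1$), each used an even number of times.
We list the parts of $\mu\in\cP$ in \emph{increasing} order, and call $\mu_1,\mu_1+\mu_2,\dots$ its \emph{partial sums}.
Let $|\mu|$ be the size of $\mu$, $\ell(\mu)$ the number of parts, and $i_m(\mu)$ the number of partial sums that are at most $m$. Put
\[\mon\mu=a^{|\mu|+\ell(\mu)}b^{\ell(\mu)},\qquad
N_m=\sum_{\substack{\mu\in\cP\\ m\text{ not a partial sum of }\mu}}\mon\mu\eps^{i_m(\mu)},\]
and define series $A_m$ by
\begin{equation}\label{eq:A}
A_0=(1+\eps)N_0,\qquad A_{m-1}+cA_m=Fh_m+(\eps+c)N_m .
\end{equation}
Finally, put
\[\Xi_g=(1+b^{-1})\Bigl(\frac{ba^2(1-u^{p-1})}{(1-u)(1-u^p)}\sideset{}{'}\sum\mon\mu\eps^{i_g(\mu)}+\frac1{1-u^3}\sideset{}{''}\sum\mon\mu\eps^{i_g(\mu)}\Bigr).\]
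Both sums are over partitions $\mu\in\cP$ with no part $1$. The first is over those that have $g$ as a partial sum. The second is empty unless $p=3$ and $g$ is odd; in that case it is over those with at least $(g+3)/2$ parts equal to $2$.

\begin{theorem}\label{thm:main}
Let $g\geq1$.
\begin{enumerate}
\item For every odd prime $p$,
\begin{equation}\label{eq:main}
Q_{g,p}=\frac1{1-u}\Bigl(A_g+F\sum_{\substack{1\leq j\leq g\\ i\geq0}}[\V]a^{i+j}c^i\,h_{g-j+1}\Bigr)-\Xi_g .
\end{equation}
\item With $V=H_1(\Sigma_g)$ and $\Gamma^i$ the divided powers,
\[Q_{g,2}=\frac{1+\eps}{1-u}\prod_{l\geq1}\frac1{1-ba^{2^l}}\sum_{i,j}[\Lambda^jV\otimes\Gamma^iV]a^{i+j}c^i.\]
\item For odd $p$, the $p$-primary torsion of $H^k(\Cn;\Z)$ is killed by $p$.
\item For $q=2,4,8,\dots$, the number of cyclic summands of order at least $2q$ in the $2$-primary torsion of $H^k(\Cn;\Z)$ is the coefficient of $t^ku^n$ in
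\[\frac{1+t^3u^2}{1-u}\sum_{i,j\geq0}\tau_{i,j}(q)(tu)^{2i+j},\]
where $\tau_{i,j}(q)$ is the explicit integer \eqref{eq:tau}.
\end{enumerate}
\end{theorem}

The theorem determines the integral cohomology. Indeed, let $\bar Q_{g,p}$ be obtained from $Q_{g,p}$ by taking dimensions and setting $s=t$. The ranks are the coefficients of $\bar Q_{g,0}$. By universal coefficients, the numbers of $p$-primary cyclic summands are the coefficients of $\frac t{1+t}(\bar Q_{g,p}-\bar Q_{g,0})$. Parts (3) and (4) give their orders.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item For $n>g$, the exponent of the $2$-primary torsion of $H^\bullet(\Cn;\Z)$ is the largest power of $2$ not exceeding $g+1$.
\item If $p\geq\max\{5,g+2\}$, then $Q_{g,p}=\Theta_1Q_{g,0}$.
\item Let $p\geq5$. The numbers $\dim H^k(\Cn;\F_p)$ are eventually constant in $n$, for every $k$, if and only if $g$ is not a partial sum of a partition in $\cP$ with no part $1$. In particular, stability fails when $p-1$ divides $g$.
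\end{enumerate}
\end{corollary}

It was known that these Betti numbers are eventually periodic in $n$ \cite{CP,KM}.
We determine the composition factors of the mapping class group action but not the extensions between them, which are non-trivial already over $\Q$ \cite{Loo,Sta}. We do not compute cup products.

\section{A model for \texorpdfstring{$H^\bullet(\Cn;\Z)$}{H(Cn;Z)}}

We write $\Z\langle z\rangle$ for the divided power algebra, with basis $z^{(k)}$.
The Pontryagin ring of the symmetric products of $\Sigma_g$ is \cite{Car,Mil}
\[\HH=\bigoplus_nH_\bullet(\SP^n\Sigma_g;\Z)=\Z[e]\otimes\Lambda V\otimes\Z\langle f\rangle,\]
where $e$ is the class of a point, $V=H_1(\Sigma_g;\Z)$, and $f$ is the fundamental class.
Doubling a divisor induces a ring homomorphism $\psi\colon\HH\to\HH$. The K\"unneth formula for the diagonal gives
\[\psi(e)=e^2,\qquad\psi(x)=2ex\quad(x\in V),\qquad\psi(f)=2(\omega+ef),\]
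where $\omega=\sum_{i=1}^gx_ix_i'$ in a suitable basis of $V$.

\begin{proposition}\label{prop:formal}
Let $\Bbbk$ be $\Z_p$ or $\F_p$, and let $\HH$ act on itself through $\psi$. Then
\[\bigoplus_nH^\bullet(\Cn;\Bbbk)\cong\Tor^{\HH\otimes\Bbbk}(\HH\otimes\Bbbk,\Bbbk).\]
The part of $\Tor_j$ with $n$ points and internal degree $m$ contributes to $H^{2n-m-j}(\Cn)$.
For $\Bbbk=\F_p$, the right-hand side is equivariantly the associated graded of a filtration preserved by the mapping class group.
\end{proposition}

\begin{proof}
Let $X$ be the singular simplicial set of $\Sigma_g$, and let $\mathcal A=\Sym(\Z X)$. Define a map of simplicial rings $\Psi\colon\mathcal A\to\mathcal A$ by $x\mapsto x^2$ for $x\in X$.
In each simplicial degree, $\mathcal A$ is free over $\Psi$ on the square-free monomials. So the derived tensor product $\mathcal A\otimes^L_{\mathcal A}\Z$ is $\mathcal A/(x^2)_{x\in X}$, which computes the homology of the symmetric products relative to their diagonals.
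By Poincar\'e duality and the Eilenberg--Zilber theorem, $\bigoplus_nH^\bullet(\Cn)$ is the homology of the bar complex $B(\Ch\mathcal A,\Ch\mathcal A,\Z)$, where $\Ch$ denotes normalized chains. This is the presentation of \cite{RW}.

Let $M$ be the simplicial abelian group whose normalized complex is $H_\bullet(\Sigma_g)$ with zero differential. Choose a homotopy equivalence $\iota\colon M\to\Z X$ inducing the identity.
The formulas for $\psi$ define a map $\psi'\colon M\to\Sym^2M$. The maps $\Psi\iota$ and $\Sym^2(\iota)\psi'$ agree on homotopy groups, and those of $M$ are free, so the two maps are homotopic.
A homotopy gives a ring map $\Sym(M\otimes\Delta^1)\to\mathcal A$, and both inclusions of $\Sym M$ in its source are equivalences of augmented rings. We may therefore replace $(\mathcal A,\Psi)$ by $(\Sym M,\psi')$ in the bar complex.

The algebra $\Ch\Sym M$ is strictly graded-commutative and has divided powers \cite{Car}. So the tautological cycles define a multiplicative quasi-isomorphism $\HH\to\Ch\Sym M$.
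It intertwines $\psi$ and $\psi'$, because it does so on $e$, $V$ and $f$ and its target is torsion-free. Hence the bar complex is quasi-isomorphic to $B(\HH,\HH,\Z)$.

The spectral sequence of the original bar complex is natural for homeomorphisms, and its second page is the stated $\Tor$. Over $\F_p$ it degenerates by a dimension count.
\end{proof}

From now on we fix a prime $p$ and work over $\Z_p$.
We record degrees by monomials, the part of $\Tor_j$ in the proposition having degree $t^{2n-m-2j}s^ju^n$. Thus $e$, $V$ and $f$ have degrees $\eps$, $a$ and $u=a^2/\eps$, and differentials have degree $b^{-1}$.
The monomials $a,b,\eps$ are independent, and the \emph{$a$-degree} is the exponent of $a$ in this basis.
We write $[Y]$ for the Poincar\'e series of $Y$, including the weights of the maximal torus of $\mathrm{Sp}_{2g}$, and we denote shifts by monomial factors.

Let $D=\Z_p\langle z\rangle$, with $z$ primitive of degree $a^2$. Put $z_j=z^{(p^j)}$, so that $z_{j-1}^p=\kappa_jz_j$ with $\kappa_j/p$ a unit. The Tate resolution \cite{Tate} of $\Z_p$ over $D$ is $D\otimes\cT$, where
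\[\cT=\Lambda[\alpha_0,\alpha_1,\dots]\otimes\Z_p\langle\beta_1,\beta_2,\dots\rangle,\qquad d\alpha_j=z_j,\quad d\beta_j=z_{j-1}^{p-1}\alpha_{j-1}-\kappa_j\alpha_j .\]
Modulo $p$, it is the tensor product of the periodic resolutions over the algebras $\F_p[z_j]/(z_j^p)$.
The generators $\alpha_j$ and $\beta_j$ have degrees $a^{2p^j}b$ and $a^{2p^j}b^2$. For a $D$-module $Y$, the complex $Y\otimes\cT$ computes $\Tor^D(Y,\Z_p)$.

In products of basis monomials of $\cT$ we omit binomial coefficients.
The series of the monomials in $\beta_j,\alpha_j,\beta_{j+1},\dots$ is $\Theta_j$. We write $\Psi_j$ for the series of the monomials in $\alpha_0,\beta_1,\dots,\alpha_{j-1},\beta_j$.
Every monomial other than $1$ and $\alpha_0$ belongs to a unique \emph{couple} $(\nu\beta_j,\nu\alpha_j)$, where $j\geq1$ and $\nu$ is counted by $\Psi_j$.
For odd $p$ we identify the monomials with $\cP$: the letter $\alpha_j$ stands for one part $2p^j-1$, and $\beta_j$ for two parts $p^j-1$. The degree of $\mu$ is then $\mon\mu$.

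Let $K=\Lambda V\otimes\Gamma V$ be the Koszul resolution of $\Z_p$ over $\Lambda V$, with differential $\delta$.
The summand $\Lambda^jV\otimes\Gamma^iV$ has degree $a^{i+j}c^i$, and we call $i$ its \emph{level}. We let $z^{(k)}$ act by $\omega^k/k!$.
For a complex $(Y,\delta)$ of $D$-modules, put
\[\MM(Y)=Y\otimes\Z_p[e]/(e^2)\otimes\Z_p\langle f\rangle,\]
with differential $e\delta$, and with $z^{(k)}$ acting by $z^{(k)}+efz^{(k-1)}$.
Resolving $\Z_p$ over each of the three factors of $\HH$ gives the following.

\begin{corollary}\label{cor:model}
The groups $H^\bullet(\Cn;\Z_p)$ and $H^\bullet(\Cn;\F_p)$ are computed by
\[K\otimes\Z_p[e]/(e^2)\otimes\Z_p\langle f\rangle\otimes\cT,\]
where $\delta$ is replaced by $2e\delta$ and $z$ acts by $2(\omega+ef)$. For odd $p$, this complex is isomorphic to $\MM(K)\otimes\cT$.
\end{corollary}

Let $\partial=\partial/\partial\alpha_0$. Write $\LL(Y)$ for the subcomplex $\MM(Y)\otimes\Lambda[\alpha_0]$ of $\MM(Y)\otimes\cT$. Its differential is $e\delta+(z+ef)\partial$. Write $\LL^0(Y)$ for the same module with differential $e\delta+z\partial$.

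\begin{lemma}\label{lem:untwist}
If $Y$ is a direct summand of $K$ that contains $1$, then $\LL(Y)\cong\LL^0(Y)$.
\end{lemma}

\begin{proof}
Let $\pi$ be the projection onto $\Z_p\cdot1$, and choose $\eta$ with $\delta\eta+\eta\delta=1-\pi$. Choose $\bar\omega\in Y$ with $\delta\bar\omega=\omega$. Since $g\geq1$, there is a homogeneous linear form $\xi$ with $\xi(\omega)=-1$.
Put $\eta'(y)=\xi(y)\cdot1$ and $\eta''(y)=\eta(y)-\xi(y)\bar\omega$. Then
\[\delta\eta''+\eta\delta+z\eta'-\eta'z=1 .\]
Let $\Phi$ be $\eta''\partial+e\eta'$ on the part without $e$, and $\eta\partial$ on the multiples of $e$. It is nilpotent.
The differential $d$ of $\LL^0(Y)$ satisfies $d\Phi-\Phi d=e\partial$, and $\Phi e\partial=0$. Hence $d(1+f\Phi)=(1+f\Phi)(d+ef\partial)$.
\end{proof}

\section{Some facts on tilting modules}

Let $L$ be the standard representation of $\SL$ over $\Z_p$. We let $D$ act on representations by the divided powers of the raising operator, and we give the weight $w$ the degree $a^w$.
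A \emph{tilting module} is a direct sum of summands of tensor powers of $L$.
A bar denotes reduction modulo $p$, and $\Fr$ the Frobenius twist. Put $\nabla_\lambda=\Sym^{\lambda-1}\bar L$, with character $\chi_\lambda$.
We use the following facts; see \cite{Don} and \cite[II.3.19, II.4, II.E]{Jan}.
\begin{itemize}
\item There is one indecomposable tilting module $T_\lambda$ of highest weight $\lambda-1$ for each $\lambda\geq1$. The modules $\bar T_\lambda$ are indecomposable, and there are no higher $\Ext$ groups between them.
\item For $\lambda\leq p$ we have $\bar T_\lambda=\nabla_\lambda$. For $0<r<p$ we have $[T_{p+r}]=\chi_{p+r}+\chi_{p-r}$.
\item For $0\leq r<p$ we have $\bar T_{p\lambda+r}=\bar T_{p+r}\otimes\bar T_\lambda^{\Fr}$. If $\lambda\geq p^j$, then $\bar T_\lambda$ is projective over the $j$-th Frobenius kernel.
\item We have $\bar T_p\otimes\nabla_\lambda^\Fr=\nabla_{p\lambda}$.
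\end{itemize}
For $0<r<p$, the module $\bar T_{p+r}\otimes\nabla_\lambda^\Fr$ is a summand of $\bar L^{\otimes r}\otimes\nabla_{p\lambda}$. So it has a good filtration, and its character gives an exact sequence
\begin{equation}\label{eq:nabla}
0\to\nabla_{p\lambda-r}\to\bar T_{p+r}\otimes\nabla_\lambda^\Fr\to\nabla_{p\lambda+r}\to0 .
\end{equation}
If $\lambda=\sum_{i\leq j}\lambda_ip^i$ in base $p$, with $\lambda_j\neq0$, then $[T_\lambda]$ is the sum of the $\chi_\nu$ over the set
\[\supp\lambda=\{\lambda_jp^j\pm\lambda_{j-1}p^{j-1}\pm\dots\pm\lambda_0\}.\]
Put $h(W)=[\Tor^D(W,\F_p)]$.

\begin{lemma}\label{lem:tor}
Let $p$ be any prime and $p^j\leq\lambda<p^{j+1}$. The torsion of $\Tor^D(T_\lambda,\Z_p)$ is killed by $p$, the group $\Tor_0$ is free, and
\[h(T_\lambda)=\Theta_{j+1}\sum_{\nu\in\supp\lambda}a\phi(\nu).\]
In particular, $\Tor_d^D(T_\lambda,\F_p)$ lies in $a$-degrees at least $2$ for $d>0$.
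\end{lemma}

\begin{proof}
Write $\cT=\cT'\otimes\cT''$, where $\cT'$ contains the generators of index at most $j$.
Rationally, the homology of $T_\lambda\otimes\cT'$ consists of the cokernel and the kernel of $z$. Its series is $\sum_\nu a\phi(\nu)$.

Modulo $p$, we have $\bar T_\lambda=T'\otimes\bar T_{\lambda_j}^{\Fr^j}$, where $T'=\bigotimes_{i<j}\bar T_{p+\lambda_i}^{\Fr^i}$ is free over the subalgebra generated by $z_0,\dots,z_{j-1}$.
Its character shows that the coinvariants $T''$ of $T'$ have dimension $|\supp\lambda|$, and that their weights differ by less than $2p^j$. So $z_j$ acts on $T''\otimes\bar T_{\lambda_j}^{\Fr^j}$ through the second factor only.
The homology of $\bar T_\lambda\otimes\cT'$ consists of the cokernel and the kernel of this action, and has dimension $2|\supp\lambda|$. This is the rational dimension, so $H(T_\lambda\otimes\cT')$ is free. Its $a$-degrees differ by less than $2p^{j+1}$.

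Now filter $T_\lambda\otimes\cT$ by the $a$-degree in $\cT''$, which is a multiple of $2p^{j+1}$. The associated graded complex is $(T_\lambda\otimes\cT')\otimes\cT''$, with $d\beta_l=-\kappa_l\alpha_l$ on $\cT''$. In each $a$-degree, at most one graded piece has homology. Hence
\[\Tor^D(T_\lambda,\Z_p)\cong H(T_\lambda\otimes\cT')\otimes H(\cT''),\]
and likewise modulo $p$. The differential of $\cT''$ is $p$ times a differential that is acyclic in positive degrees. The claims follow.
\end{proof}

The function $h$ extends linearly to characters, and
\begin{equation}\label{eq:hchi}
h(\chi_\lambda)=a^{1-\lambda}h_\lambda .
\end{equation}
To see this, sum the right-hand side over $\supp\lambda$. For $1\leq l\leq j$, changing the signs of all digits below $p^l$ is an involution of $\supp\lambda$ that is congruent to $\nu\mapsto-\nu$ modulo $2p^l$. So the terms $\phi_{p^l}$ cancel. For $l>j$ we have $\phi_{p^l}=\phi$ on $\supp\lambda$, and the sum telescopes to $h(T_\lambda)$.

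\emph{Until Section~\ref{sec:two}, the prime $p$ is odd.}
The exact sequence $0\to a^2W\to aL\otimes W\to W\to0$ gives a connecting homomorphism on $\Tor^D(W,\F_p)$. Let $\rho(W)$ be the series of $\Tor^D(W,\F_p)$ modulo the kernel of this homomorphism.

\begin{lemma}\label{lem:rho}
We have $\rho(T_{2p^j-1})=ba^2\Theta_{j+1}$ for $j\geq0$, and $\rho(T_{p^j-1})=b^2a^{2+p^j}\Theta_j$ for $j\geq1$. For all other $\lambda$, $\rho(T_\lambda)=0$.
\end{lemma}

\begin{proof}
The long exact sequence gives $(1+b^{-1})\rho(W)=(1+a^2)h(W)-a\,h(L\otimes W)$.
Put $\Delta\phi(\nu)=(a+a^{-1})\phi(\nu)-\phi(\nu-1)-\phi(\nu+1)$, and define $\Delta\phi_q$ likewise. Let $p^j\leq\lambda<p^{j+1}$. By \eqref{eq:hchi} and the same cancellation as above,
\[(1+b^{-1})\rho(T_\lambda)=a^2\sum_{\nu\in\supp\lambda}\Bigl(\Delta\phi(\nu)+\sum_{l>j}(\Theta_l-\Theta_{l+1})\Delta\phi_{p^l}(\nu)\Bigr).\]
For $0<\nu<q$, the only non-zero values are $\Delta\phi(1)=\Delta\phi_q(1)=1+b$ and $\Delta\phi_q(q-1)=\phi(q)$.
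Now $1\in\supp\lambda$ exactly when $\lambda=2p^j-1$. For $l>j$, we have $p^l-1\in\supp\lambda$ exactly when $\lambda=p^l-1$.
Finally, $(\Theta_l-\Theta_{l+1})\phi(p^l)=b(1+b)a^{p^l}\Theta_l$.
\end{proof}

We now consider direct sums of shifted tilting modules $a^kc^iT$, together with an $\SL$-equivariant action of the exterior algebra $\Lambda L$ that lowers both $k$ and the level $i$ by one. We call these \emph{objects}.
The highest weight vector of $L$ acts as a $D$-linear differential $\delta$. On tensor products, $L$ acts by odd derivations. The basic objects are
\[P=\Lambda L=\Z_p\oplus acL\oplus a^2c^2\Z_p,\qquad U=aL\oplus a^2c\,\Z_p,\]
related by an $\SL$-split exact sequence $0\to\Z_p\to P\to cU\to0$. As complexes, $P$ is acyclic and $U$ is a resolution of $\Z_p$.

An object is \emph{induced} if it is of the form $P\otimes W$, with $L$ acting by zero on $W$. Induced objects have the lifting property for $\SL$-split surjections.
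For any object $Y$, the object $P\otimes Y$ is induced. Indeed, if $v$ generates $P$, the map $\xi\otimes y\mapsto\xi(v\otimes y)$, for $\xi\in\Lambda L$, is a unitriangular isomorphism from an induced object.
The Krull--Schmidt theorem holds for objects of finite rank. As $P\otimes T_\lambda$ has the same endomorphism ring as $T_\lambda$, summands of induced objects are induced. We can thus write
\[U^{\otimes m}=X_m\oplus(\text{induced}),\]
where $X_m$ has no induced summand. The complex $X_m$ is a resolution of $\Z_p$, and its part of level $i$ is $a^{m+i}c^i$ times a tilting module.

\begin{lemma}\label{lem:K}
As a complex of $D$-modules graded by torus weights, $K\cong X_g\oplus P\otimes W$ for some direct sum $W$ of shifted tilting modules.
\end{lemma}

\begin{proof}
Suppose $g=1$. For each monomial $\gamma\in\Gamma^mV$, choose $\gamma'\in V\otimes\Gamma^{m+1}V$ of the same torus weight with $\delta\gamma'=\omega\gamma$.
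The elements $\gamma',\gamma,\omega\gamma,\delta\gamma$ span a shifted copy of $P$ if $m>0$, and a copy of $U$ if $m=0$. By exactness, $K$ is the direct sum of these copies.
In general, $K$ is the tensor product of $g$ complexes of genus one. The term $U^{\otimes g}$ is the only one without a factor $P$.
\end{proof}

Let $J_m$ be the sum of $\mon\mu\eps^{i_m(\mu)-1}$ over the $\mu\in\cP$ that have $m$ as a partial sum, and let $I_m=\sum_{\mu\in\cP}\mon\mu\eps^{i_m(\mu)}$. Then
\begin{equation}\label{eq:IJN}
I_{m-1}=N_m+J_m,\qquad I_m=N_m+\eps J_m .
\end{equation}

\begin{proposition}\label{prop:W}
For $m\geq1$ there are $\SL$-split exact sequences
\begin{equation}\label{eq:XW}
0\to X_{m-1}\to P\otimes W_{m-1}\to cX_m\to0,
\end{equation}
and $\rho(W_{m-1})\leq J_m$ coefficientwise.
\end{proposition}

\begin{proof}
Tensor $0\to\Z_p\to P\to cU\to0$ with $X_{m-1}$. The quotient is the sum of $cX_m$ and an induced object. The latter lifts to the middle term and splits off. This gives \eqref{eq:XW}.

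Splice these sequences and reduce modulo $p$. We get an injective resolution of $\F_p$ over $\Lambda\bar L$, whose socles $c^m\bar W_m$ form a complex computing $\Ext_{\Lambda\bar L}(\F_p,\F_p)=\Sym\bar L$.
Let $W_{m,i}$ be the part of level $i$ of $W_m$, with its shift $a^{m+i}c^i$ removed. For every $\lambda\geq1$ we obtain a finite tilting resolution
\[\dots\to\bar W_{\lambda-2,1}\to\bar W_{\lambda-1,0}\to\nabla_\lambda\to0 .\]
It is minimal. Indeed, an invertible component $\bar T_\nu\to\bar T_\nu$ would give a composite $P\otimes T_\nu\to X_m\to P\otimes T_\nu$, up to shifts, that is injective modulo $p$ on the socle. This composite would be an isomorphism, but $X_m$ has no induced summand.
As there are no higher $\Ext$ groups between tilting modules, this resolution is a direct summand of every finite tilting resolution of $\nabla_\lambda$.

We build one such resolution $R(\lambda)$ recursively. Put $R(\lambda)=\bar T_\lambda$ for $\lambda<p$, and $R(p\lambda)=\bar T_p\otimes R(\lambda)^\Fr$. For $0<r<p$, let $R(p\lambda+r)$ be the cone of a lift
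\[R(p\lambda-r)\to\bar T_{p+r}\otimes R(\lambda)^\Fr\]
of the inclusion in \eqref{eq:nabla}.
Let $G_\nu(a,b)$ be the series whose coefficient of $a^\lambda b^i$ is the multiplicity of $\bar T_\nu$ in $R(\lambda)_i$, and put $G_0=1$. The recursion gives
\[G_{p\nu+r}(a,b)=G_\nu(a^p,b)\,\frac{a^r+ba^{2p-r}}{1-b^2a^{2p}}\qquad(\nu\geq0,\ 0<r<p).\]
Therefore $G_{p^j-1}=a^{p^j-1}\Psi_j$ and $G_{2p^j-1}=(ab)^{-1}(\Psi_{j+1}-\Psi_j)$.

A summand of $R(\lambda)_i$ accounts for a summand of $W_{\lambda-i-1}$ shifted by $a^{\lambda-1}c^i$.
Let a tilde denote the substitution $(a,b)\mapsto(ax,c/x)$, which sends $\mon\mu$ to $\mon\mu\eps^{\ell(\mu)}x^{|\mu|}$. By Lemma~\ref{lem:rho},
\begin{align*}
\sum_m\rho(W_{m-1})x^m&\leq a^{-1}\sum_\nu\tilde G_\nu\,\rho(T_\nu)\\
&=\sum_{j\geq1}\tilde\Psi_j\,x^{p^j-1}b^2a^{2p^j}\Theta_j+\eps^{-1}\sum_{j\geq0}(\tilde\Psi_{j+1}-\tilde\Psi_j)\Theta_{j+1}.
\end{align*}
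This counts partitions in $\cP$ with a chosen partial sum. The first sum counts the partial sums that end between the two parts of a letter $\beta_j$. The second counts those that end with a whole letter $\alpha_j$ or $\beta_{j+1}$. The total is $\sum_mJ_mx^m$.
\end{proof}

\section{The cohomology at odd primes}

By Corollary~\ref{cor:model} and Lemma~\ref{lem:K}, we must study $\MM(P\otimes W)$ and $\MM(X_g)$.

\begin{lemma}\label{lem:induced}
The complex $\MM(P\otimes W)$ is quasi-isomorphic over $D$ to four shifted copies of $W\otimes\Z_p\langle f\rangle$, the shifts being the four monomials of $F$. The same holds if the terms $ef$ in the action of $D$ are omitted.
\end{lemma}

\begin{proof}
Since $\MM(P\otimes W)=\MM(P)\otimes W$, we may take $W=\Z_p$. Consider first the analogous complex over the polynomial ring $\Z_p[f]$.
Its homology is free over $\Z_p[f]$, with trivial action of $D$. Ignoring $b$, the generators have degree $1$ in $H_0$, degrees $t^4u^2$ and $t^4u^3$ in $H_1$, and degree $t^8u^5$ in $H_2$.

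The Postnikov invariants lie in $\Ext_D(\Z_p,\Z_p)\otimes\Z_p[f]$. Those between consecutive homology groups involve the $a$-degree $4$, in which $\cT$ vanishes.
The remaining one is $f^3$ times a class in $\Ext^3_D(\Z_p,\Z_p)$ of $a$-degree $8$. This group is $\Z/3$ if $p=3$, and zero otherwise.
As $f^3=6f^{(3)}$, the invariant vanishes after base change to $\Z_p\langle f\rangle$. It also vanishes for $f=0$.
\end{proof}

For an object $Y$, filtering by level gives a spectral sequence with $E^1(Y)=\Tor^D(Y,\F_p)$ and $d^1=\delta$.
For $Y=X_m$ it converges to $\cT\otimes\F_p$. Let $\Fil^m_i$ be the resulting increasing filtration on $\cT\otimes\F_p$.

\begin{proposition}\label{prop:degen}
The spectral sequence of $X_m$ degenerates at $E^2$, and $\Fil^m_i$ is spanned by the monomials $\mu$ with $i_m(\mu)\leq i$. Moreover $\rho(W_{m-1})=J_m$.
\end{proposition}

\begin{proof}
Let $C(Y)=Y\otimes\cT\otimes\F_p[e]$, with $\delta$ replaced by $e\delta$. It is a sum of shifted copies of $\F_p[e]$ and of complexes $e^r\colon\F_p[e]\to\F_p[e]$. The latter correspond to the differentials $d^r$.
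Let $\cN(Y)$ be the quotient of $H(C(Y))$ by the kernel of $e$. Then $\cN(Y)$ is torsion-free exactly when the spectral sequence degenerates at $E^2$, and $\cN(X_m)$ modulo torsion is $\bigoplus_ie^i\Fil_i^m$.

We can also describe $\cN(Y)$ by d\'ecalage, as the homology of $\{y\in C(Y)\mid dy\in eC(Y)\}$ for the differential $d/e$. The underlying group of this complex is an additive functor of the $D$-module $Y$. So \eqref{eq:XW} gives a long exact sequence
\[\dots\to\cN(X_m)\to\cN(X_{m-1})\to\cN(P\otimes W_{m-1})\to c\,\cN(X_m)\to\cdots\]
in which the first map preserves degrees.
By the definition of $\rho$, we have $[E^2(P\otimes W)]=(1+c\eps)\rho(W)$, and $E^3(P\otimes W)=0$. Hence $[\cN(P\otimes W)]=\rho(W)$, and this module is torsion.

Fix an $a$-degree $w$. Let $\sigma_m$ be the sum of the $\eps$-degrees of a homogeneous basis of $\cN(X_m)$ modulo torsion. On torsion-free quotients, the map $\cN(X_m)\to\cN(X_{m-1})$ is injective with cokernel of dimension $\sigma_m-\sigma_{m-1}$. Therefore
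\begin{equation}\label{eq:count}
\sigma_m-\sigma_{m-1}\leq\dim\operatorname{coker}\bigl(\cN(X_m)\to\cN(X_{m-1})\bigr)\leq\dim\rho(W_{m-1})\leq\dim J_m,
\end{equation}
where the dimension of a series is the sum of its coefficients in $a$-degree $w$.

We have $\sigma_0=0$. For $m\geq w$, Lemma~\ref{lem:tor} shows that $E^1(X_m)$ reduces to $\Tor_0$ in $a$-degree $w$. The level of a class is then its homological degree. So $\sigma_m$ is the sum of $\ell(\mu)$ over the monomials of $a$-degree $w$, which is $\sum_m\dim J_m$.
Thus all the inequalities \eqref{eq:count} are equalities. We obtain $\rho(W_{m-1})=J_m$ and short exact sequences
\[0\to\cN(X_m)\to\cN(X_{m-1})\to\cN(P\otimes W_{m-1})\to0 .\]
By induction $\cN(X_m)$ is torsion-free, and by \eqref{eq:IJN} its generators have series $I_m$.

It remains to identify the filtration. The algebra $\Ext_D(\Z_p,\F_p)$ is free graded-commutative on classes $\alpha_j^*,\beta_j^*$, and its monomials are dual to ours up to sign.
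Let $\Fil_m^{\geq i}$ be the annihilator of $\Fil^m_{i-1}$. It can be computed from $U^{\otimes m}$, since the induced summands are acyclic. The cup product and $U^{\otimes m}\otimes U^{\otimes m'}=U^{\otimes(m+m')}$ give
\[\Fil_m^{\geq i}\cdot\Fil_{m'}^{\geq i'}\subseteq\Fil_{m+m'}^{\geq i+i'}.\]
Each of $\alpha_j,\beta_j$ is the only monomial of its degree. So the series $I_m$ shows that
\[\alpha_j^*\in\Fil^{\geq1}_{2p^j-1},\qquad\beta_j^*\in\Fil^{\geq1}_{p^j-1}\cap\Fil^{\geq2}_{2p^j-2}.\]
Multiplying, we get $\mu^*\in\Fil_m^{\geq i_m(\mu)}$ for every $\mu$. Comparing dimensions with $I_m$ completes the proof.
\end{proof}

Put $X=X_g$, $E=E^1(X)$ and $\cH=E^2(X)$. The space $\cH$ has the monomials as a basis, and $\mu$ has level $i_g(\mu)$ and $\Tor$-degree $\ell(\mu)-i_g(\mu)$.
The \emph{gap} of a couple is
\begin{equation}\label{eq:gap}
i_g(\nu\beta_j)-i_g(\nu\alpha_j)=\begin{cases}0&\text{if }g<|\nu|+p^j-1,\\2&\text{if }g=|\nu|+2p^j-2,\\1&\text{otherwise.}\end{cases}
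\end{equation}
If the gap is $1$, the two members have the same $\Tor$-degree, which is $0$ or $1$. If it is $2$, then $\nu\beta_j$ and $\nu\alpha_j$ have $\Tor$-degrees $0$ and $1$.

Let $\bb$ be the Bockstein on $E$ and on $\cH$. On $\cH$ it is the associated graded of the Bockstein of $\cT$, which is the derivation sending each $\beta_j$ to a unit multiple of $\alpha_j$.
Call a letter $\alpha_l$ of a monomial \emph{inner} if $l$ is not the largest index that occurs. Apart from the term $\nu\beta_j\mapsto\nu\alpha_j$ within each couple, every term of this derivation increases the number of inner letters.

\begin{lemma}\label{lem:bock}
\begin{enumerate}
\item The homology $H(\cH,\bb)$ has the same series as the set formed by $1$, $\alpha_0$, and the members of the couples of positive gap.
\item There is a decomposition $E=E'\oplus\cH\oplus E''$ of complexes for $\bb$, such that $\delta$ vanishes on $\cH\oplus E''$ and maps $E'$ isomorphically onto $E''$.
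\end{enumerate}
\end{lemma}

\begin{proof}
The part of $\Tor$-degree $0$ splits off for $\bb$, because integrally $\Tor_0$ is free. We may discard it.
Filter $\cH$ by the number of inner letters. On the associated graded, $\bb$ cancels the couples of gap $0$. What remains has $\Tor$-degree $1$, so there are no further differentials. This proves (1).

Let $Z_i$ and $B_i$ be the kernel and the image of $\delta$ in level $i$. We have exact sequences
\[0\to B_i\to Z_i\to\cH_i\to0,\qquad0\to Z_{i+1}\to E_{i+1}\to B_i\to0 .\]
The $\bb$-homology of $\cH_i$ lies in $\Tor$-degree $1$, and so does that of $E_i$ by Lemma~\ref{lem:tor}. Starting from $Z_0=E_0$, induction shows the same for $B_i$ and $Z_i$. All connecting maps therefore vanish, and the sequences split.
\end{proof}

Let $\cS=\Z_p[e]\otimes\Z_p\langle f\rangle$, and let $\ff$ be the ideal generated by the $f^{(k)}$ with $k\geq1$.
Define $\tilde\MM=X\otimes\cS\otimes\cT$ like $\MM(X)\otimes\cT$, but without imposing $e^2=0$. Thus $z^{(k)}$ acts by $\sum_iz^{(k-i)}e^if^{(i)}$.

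\begin{lemma}\label{lem:residual}
Up to homotopy, $\tilde\MM$ is the direct sum of two complexes. The first is the cone of $e$ on $\tilde E'\otimes\cS$, where $\tilde E'$ is a direct summand of $X\otimes\cT$. The second is a complex $\cR$ with an $\cS$-basis $\{[\mu]\}_{\mu\in\cP}$, of degrees $\mon\mu\eps^{i_g(\mu)}$, with the following properties.
\begin{enumerate}
\item Modulo $\ff$, the differential is divisible by $p$. Modulo $(p,\ff)$, the quotient $d/p$ is the Bockstein of $\cT$, each term $\mu\mapsto\mu'$ being multiplied by $e^{i_g(\mu)-i_g(\mu')}$.
\item Modulo $(p,e^2)$, the only non-zero differentials of basis elements are the following, where $\mu$ has no part $1$:
\begin{enumerate}
\item $d[\alpha_0\mu]=ef[\mu]$, if $g$ is a partial sum of $\mu$;
\item $d[\beta_1\mu]=ef^2[\alpha_0\mu]$, if $p=3$, $g$ is odd, and $\mu$ has at least $(g-1)/2$ parts equal to $2$.
\end{enumerate}
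\end{enumerate}
\end{lemma}

\begin{proof}
The differential of $\tilde\MM$ is $d=d_0+e\theta$, where $d_0$ is the differential of $X\otimes\cT$. We have $\theta\equiv\delta$ modulo $\ff$, and modulo $e$ the entries of $\theta$ are polynomials in $f$.
Gaussian elimination of a maximal contractible summand of $X\otimes\cT$ replaces it by a complex $\tilde E$ lifting $E$, with $d_0=p\tilde\bb$. This step preserves the stated properties of $\theta$.
By Lemma~\ref{lem:tor}, $\tilde\bb$ has torsion-free homology. So cycles of $\bb$ lift to cycles, and Lemma~\ref{lem:bock}(2) lifts to a decomposition $\tilde E=\tilde E'\oplus\tilde\cH\oplus\tilde E''$ for $d_0$.

Let $\pi''$ be the projection onto $\tilde E''\otimes\cS$. By the graded Nakayama lemma, $\pi''\theta$ is an isomorphism on $\tilde E'\otimes\cS$. The equation $d^2=0$ gives $d\theta=-\theta d_0$ and $\theta d=-d_0\theta$. Hence
\[(\tilde E'\otimes\cS)\oplus\theta(\tilde E'\otimes\cS)\qquad\text{and}\qquad\cR=\ker\pi''\cap\ker\pi''\theta\]
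are complementary subcomplexes. The first is the cone of $e$. The second projects isomorphically onto $\tilde\cH\otimes\cS$. Its differential is $d_0$ plus $e$ times a Schur complement of $\theta$, so modulo $e^2$ its entries are polynomials in $f$.

By Proposition~\ref{prop:degen}, $\cR/(p,\ff)$ has zero differential and equals $\cN(X)$. Let $[\mu]$ be a homogeneous lift of $e^{i_g(\mu)}\mu$.
Setting $e=1$ makes the cone contractible. Since $X$ resolves $\Z_p$, the augmentation gives a homotopy equivalence from $\cR|_{e=1}$ to the Tate resolution in the variable $f$. Both complexes are minimal, so this is an isomorphism. It sends $[\mu]$ to $\mu$ modulo $(p,\ff)$. This proves (1), the powers of $e$ being determined by degrees.

For (2) we may reduce modulo $p$ and the $f^{(k)}$ with $k\geq p$, and so work over $\F_p[f]/(f^p)$.
The $a$-degree of a monomial is $2$ or $0$ modulo $2p$, according as it contains $\alpha_0$ or not. So a homogeneous matrix entry divisible by $f$ is either a multiple of $f$ that removes $\alpha_0$, or a multiple of $f^{p-1}$ that inserts it.
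Any composite of two such entries vanishes. The above isomorphism therefore does not change the matrix of the differential. Restoring $e$, we get
\[d[\alpha_0\mu]=e^{1+i_g(\alpha_0\mu)-i_g(\mu)}f[\mu],\qquad d[\beta_1\mu]=e^{p-1+i_g(\beta_1\mu)-i_g(\alpha_0\mu)}f^{p-1}[\alpha_0\mu]\]
for $\mu$ with no part $1$, and no other terms.

Now $i_g(\alpha_0\mu)=1+i_{g-1}(\mu)$, which gives (a).
Moreover $i_g(\beta_1\mu)\geq i_g(\mu)\geq i_g(\alpha_0\mu)-1$. So the second exponent is $1$ only if $p=3$ and $i_g(\beta_1\mu)<i_g(\alpha_0\mu)$.
For $p=3$, the $k$-th partial sum of $\beta_1\mu$ exceeds that of $\alpha_0\mu$ only if the first $k-1$ parts of $\mu$ equal $2$. The two sums are then $2k$ and $2k-1$. This gives (b).
\end{proof}

The complex $\cR/(e^2)$ has the $\Z_p$-basis $e^\eta f^{(m)}[\mu]$, with $\eta\in\{0,1\}$ and $m\geq0$.
Modulo $p$, its differential matches some of these elements in disjoint pairs, which we call \emph{cancellations}. Those of type (a) occur for $m\not\equiv-1\pmod p$, and those of type (b) for $m\equiv0\pmod3$. The series of all cancelled elements is $\Xi_g$.

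\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $\mathrm m(Y)$ be the series of the homology of $C(Y)/(e^2)$. This homology consists of the kernel of $\delta$ on $E^1(Y)$ and $e$ times its cokernel. Hence
\[(1+c)\,\mathrm m(Y)=(1+c\eps)[E^1(Y)]+(\eps+c)[E^2(Y)].\]
The series $[E^1]$ is additive in \eqref{eq:XW}. By Proposition~\ref{prop:degen} and \eqref{eq:IJN}, the failure of additivity of $[E^2]$ is $I_{m-1}+cI_m-(1+c\eps)J_m=(1+c)N_m$.
Together with Lemma~\ref{lem:induced}, this gives
\[\mathrm m(X_{m-1})+c\,\mathrm m(X_m)=Fh(W_{m-1})+(\eps+c)N_m .\]

Put $O_m=a^m\chi_{m+1}+a^{m+1}c\chi_m$, so that $O_0=1$ and $O_{m-1}+cO_m=[P]a^{m-1}\chi_m$. By \eqref{eq:XW}, we have $[X_m]=O_m+[P]W'_m$, where the virtual characters $W'_m$ are defined by
\[W'_0=0,\qquad W'_{m-1}+cW'_m=[W_{m-1}]-a^{m-1}\chi_m .\]
By \eqref{eq:hchi}, the series $\mathrm m(X_m)-Fh(W'_m)$ satisfy the recursion \eqref{eq:A}. So they are the $A_m$.

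The character formula \cite[Corollary 3.9]{Pag} states that
\[[K]=O_g+[P]W^0,\qquad W^0=\sum_{\substack{1\leq j\leq g\\ i\geq0}}[\V]a^{g+i}c^i\chi_{g-j+1}.\]
In level $i$, all our characters are $a^{g+i}c^i$ times $\SL$-characters. So the module $W$ of Lemma~\ref{lem:K} has the character $W^0-W'_g$ for the product of $\SL$ and the torus. Lemmas~\ref{lem:induced} and~\ref{lem:residual} give
\[Q_{g,p}=\frac{\mathrm m(X_g)+Fh(W)}{1-u}-\Xi_g=\frac{A_g+Fh(W^0)}{1-u}-\Xi_g .\]
By \eqref{eq:hchi}, this is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
By Lemmas~\ref{lem:tor} and~\ref{lem:induced}, the torsion coming from $P\otimes W$ is killed by $p$. The same holds for the cone in Lemma~\ref{lem:residual}, since modulo $e^2$ it has the homology of two copies of $\tilde E'\otimes\Z_p\langle f\rangle$.

It remains to treat $\cR/(e^2)$. We fix an $a$-degree, in which this complex has finite rank. It suffices to show that the rational rank of $d$ is at most the rank of $d$ modulo $p$ plus the rank of the Bockstein.
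For a couple of gap $\gamma$, call a pair
\[\bigl(e^\eta f^{(m)}[\nu\beta_j],\ e^{\eta+\gamma}f^{(m)}[\nu\alpha_j]\bigr),\qquad\eta+\gamma\leq1,\]
a \emph{link}. A link is \emph{broken} if one of its members belongs to a cancellation. The required inequality follows from the next three steps.

\emph{Step 1: the rank of the Bockstein is at least the number of unbroken links.}
The uncancelled basis elements form a basis of the homology modulo $p$. Order them first by $m$, then by the number of inner letters. By Lemma~\ref{lem:residual}(1), the submatrix of the Bockstein from the first members of the unbroken links to their second members is triangular with invertible diagonal.

\emph{Step 2: there are at most as many broken links as cancellations.}
Consider a cancellation of type (a), between multiples of $[\alpha_0\mu]$ and $e[\mu]$, where $\mu$ belongs to the couple $(\nu\beta_j,\nu\alpha_j)$.
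If $g\leq|\nu|$, then both members of the couple give cancellations, and the gaps involved are $0$. These two cancellations break exactly two links.
Suppose $g>|\nu|$. If $\mu=\nu\beta_j$, the gap of $\mu$ is positive by \eqref{eq:gap}, so $e[\mu]$ is in no link. If $\mu=\nu\alpha_j$, then $g=|\mu|$ and the gap of $\alpha_0\mu$ is $2$, so $[\alpha_0\mu]$ is in no link. In both cases at most one link is broken.

Consider now a cancellation of type (b), between multiples of $[\beta_1\mu]$ and $e[\alpha_0\mu]$. If $\mu=1$, the latter is in no link. Otherwise let $\mu$ belong to $(\nu\beta_j,\nu\alpha_j)$.
If $\nu$ has at least $(g-1)/2$ parts equal to $2$, then $g\leq|\nu|+1$. Again the gaps are $0$, and two cancellations break two links.
If not, then $\mu=\nu\beta_1$ and $g\geq|\nu|+3$. The gap of $\alpha_0\mu$ is then positive, so $e[\alpha_0\mu]$ is in no link.

\emph{Step 3: the rational rank of $d$ is at most the number of links.}
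Rationally, $\MM(X)\otimes\cT$ is quasi-isomorphic to $\LL(X)$. By Lemma~\ref{lem:untwist}, the rank does not change if we omit the terms involving $f$. So it is enough to consider $\cR/(\ff,e^2)$ in an $a$-degree $w$. We may assume $w>2$, since $1$ and $\alpha_0$ are cycles there.

In this degree, $(\cR/\ff)\otimes\Q_p$ becomes acyclic for $e=1$. So it is a sum of complexes $e^r\colon\Q_p[e]\to\Q_p[e]$. Let $n_r$ be their multiplicities, and let $k_\gamma$ be the number of couples of gap $\gamma$.
We have $\sum n_r=k_0+k_1+k_2$, and we must show that $2n_0+n_1\leq2k_0+k_1$.

Since $\tilde\bb$ has torsion-free homology, the homology of $(\cR/(\ff,e))\otimes\Q_p$ has the series of Lemma~\ref{lem:bock}(1). Hence $n_0=k_0$.
Moreover, the part of $\Tor$-degree $0$ of this homology has Euler characteristic $\pm k_2$. Indeed, the couples of gap $1$ contribute nothing, and in a couple of gap $2$ the member $\nu\beta_j$ has $w-g$ parts.
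A summand with $r=1$ has both generators in the same $\Tor$-degree, so it also contributes nothing. A summand with $r\geq2$ contributes at most $1$ in absolute value.
Thus $\sum_{r\geq2}n_r\geq k_2$, and so $n_1\leq k_1$.
\end{proof}

\section{The cohomology at the prime two}\label{sec:two}

Let $p=2$, and let $Z_{i,j}$ be the image of $\delta$ in $\Lambda^jV\otimes\Gamma^iV$. It is zero for $j\leq0$, and for $j\geq1$ it has rank
\[r_{i,j}=\binom{i+j-1}i\binom{2g+i}{i+j};\]
see \cite[Lemmas 3.2 and 3.3]{Pag}. We put $r_{i,j}=0$ for $j\leq0$.
For $q=2^v$ with $v\geq1$, let $\pi_q(N,l)$ be the number of partitions of $N$ into $l$ parts taken from $\{2,4,8,\dots,q\}$. This is the coefficient of $a^Nb^l$ in $\Psi_v$. Define
\begin{equation}\label{eq:tau}
\tau_{i,j}(q)=\begin{cases}
\displaystyle\sum_{k\geq1}(r_{i,j-2kq}-r_{i,j-2kq-2})+\sum_{l\geq i}(-1)^{l-i}\pi_q(i+j-2q,l)&\text{if }j\leq g+1,\\[2ex]
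\displaystyle\sum_{k\geq1}(r_{i,j+2kq-2}-r_{i,j+2kq})&\text{if }j\geq g+2 .
\end{cases}
\end{equation}
For $i=0$, the next lemma also follows from Wilson's diagonal form for inclusion matrices \cite{Wil}.

\begin{lemma}\label{lem:smith}
The torsion of $Z_{i,j}/\omega Z_{i,j-2}$ has exactly $\tau_{i,j}(q)$ cyclic summands of order at least $q$.
\end{lemma}

\begin{proof}
The $D$-module $\Lambda V$ is a sum of modules $a^gL^{\otimes r}$. By Lemma~\ref{lem:tor}, it is free in degrees at most $g+1$. For $d\geq1$, the $d$-th term of its minimal resolution starts in degree at least $g+2d$, because modulo $2$ each step raises the lowest degree by at least $2$.
Let $M$ be a $D$-module in non-negative degrees, and grade $M\otimes_D\Lambda V$ by total $a$-degree, which we call the exterior degree. The hyperhomology spectral sequence gives
\begin{equation}\label{eq:range}
H_i(M\otimes_DK)\cong\Tor_i^D(M,\Z_2)\quad\text{in exterior degrees at most }g-1 .
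\end{equation}

Let $M_q$ be the kernel of $z$ on $D\otimes(q^{-1}\Z/\Z)$. Put $M_1=0$, $\bar M_q=M_q/M_{q/2}$ and $M_\infty=\bigcup M_q$.
The module $\bar M_q$ has the basis $q^{-1}z^{(m-1)}$, where $m$ is a positive multiple of $q$. It is isomorphic to $a^{2q-2}D/(2,z_0,\dots,z_{v-1})$. Hence $\Tor^D(\bar M_q,\Z_2)$ has the series $a^{2q-2}\Psi_v$.

On the other hand, $a^2M_\infty$ is the kernel of $D/(z)\to\Z_2$. So $a^2\Tor_i^D(M_\infty,\Z_2)$ is the torsion of $H_{i+1}(\cT)$, which has one summand $\Z/2$ for each couple.
The series of the lengths of $\Tor^D(M_\infty,\Z_2)$ is therefore $\sum_{v\geq1}a^{2^{v+1}-2}\Psi_v$, the sum of the series just found. It follows that all the connecting maps in $\Tor^D(-,\Z_2)$ of the sequences $0\to M_{q/2}\to M_q\to\bar M_q\to0$ vanish.

Suppose $j\leq g+1$. Then $\omega$ is injective on $Z_{i,j-2}$, and the subgroup of $Z_{i,j}/\omega Z_{i,j-2}$ killed by $q$ is the kernel of $\omega$ on $Z_{i,j-2}\otimes(q^{-1}\Z/\Z)$.
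By freeness, this is the group of cycles of $M_q\otimes_DK$ in level $i$ and exterior degree $j-2$. For any $M$ of finite length in each degree, \eqref{eq:range} shows that the length $\zeta(M)$ of this group of cycles is
\[\sum_{l\geq1}(-1)^{l-1}\len(M\otimes_DK)_{i+l,\,j-2-l}+\sum_{l\geq i}(-1)^{l-i}\len\Tor_l^D(M,\Z_2)_{i+j-2}.\]
Here the subscripts are the level and the exterior degree in the first sum, and the $a$-degree in the second.
Both sums are additive in the above short exact sequences. The number we want is thus $\zeta(M_q)-\zeta(M_{q/2})=\zeta(\bar M_q)$.
In our range, $\bar M_q\otimes_D\Lambda V$ has the series
\[a^{-2}(1+a)^{2g}\sum_{k\geq1}\bigl(a^{2kq}-a^{2kq+2}\bigr).\]
By the exactness of $K$, the two sums become the two sums in the first line of \eqref{eq:tau}.

Suppose $j\geq g+2$. The transpose $Z_{i,j}^*\to Z_{i,j-2}^*$ has the same elementary divisors.
The wedge pairing identifies $K^*$ with $\Lambda V\otimes\Sym V^*$, and $Z_{i,j}^*$ with the cycles in $\Lambda^{2g+1-j}V\otimes\Sym^{i+1}V^*$. The exterior degree $2g+1-j$ is at most $g-1$, so the same argument applies.
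The homology of $K^*$ lies in $\Lambda^{2g}V\otimes\Sym^0V^*$, so now $M\otimes_DK^*$ is exact in our range. Only the first sum remains, and it gives the second line of \eqref{eq:tau}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) and (4)]
In the complex of Corollary~\ref{cor:model}, $z_j$ acts by $2^{2^j}(\omega+ef)^{(2^j)}$, and $\kappa_j$ is twice a unit. So the differential is $d=2d'$ for a derivation $d'$. This proves (2).

For $j\geq1$, the elements $\alpha'_j=d'\beta_j$ can replace the $\alpha_j$ as exterior generators. For the differential $d'$, our complex is then the tensor product of $\LL(K)$ with the complexes $\Lambda[\alpha'_j]\otimes\Z_2\langle\beta_j\rangle$, each of which resolves $\Z_2$.
The elementary divisors of $d$ are twice those of $d'$. So for $q\geq2$, the summands $\Z/2q$ of the cohomology correspond, degree by degree, to the summands $\Z/q$ of $H(\LL(K))$.

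By Lemma~\ref{lem:untwist} we may replace $\LL(K)$ by $\LL^0(K)$. Let $K_i$ be the part of $K$ of level $i$, and put $Z_i=\bigoplus_jZ_{i,j}$. Then $\LL^0(K)$ is the tensor product of $\Z_2\langle f\rangle$ with the direct sum of the complexes
\[K_i\alpha_0\to K_i\oplus eK_{i-1}\alpha_0\to eK_{i-1}\qquad(i\geq0).\]
The torsion in their homology is the torsion of the cokernels of the two maps.
Since $\delta$ has saturated image, the first cokernel has the torsion of $K_i/\omega\ker\delta$, which is that of $Z_i/\omega Z_i$. For $i=0$ this uses that $\omega$ is a primitive vector.
The second cokernel is free for $i\leq1$. For $i\geq2$, the map $\delta$ identifies it with $c\eps\,(Z_{i-2}/\omega Z_{i-2})$.
Thus the torsion of each $Z_{i,j}/\omega Z_{i,j-2}$ occurs with the shifts $a^{i+j}c^i(1+c\eps)/(1-u)$. Setting $s=t$ and applying Lemma~\ref{lem:smith} gives (4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
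If $2q>g+1$, every term in \eqref{eq:tau} vanishes. If $2q\leq g+1$, then $\tau_{0,2q}(q)=1$, which gives a summand of order at least $2q$ for all $n\geq2q$.
For $n\geq2$ there is always some $2$-torsion, since the first Betti number is $2g+1$ modulo $2$ and $2g$ rationally. This proves (1).

Under the hypothesis of (2) we have $\Xi_g=0$ and $N_0=(1+ba^2)\Theta_1$. Also $N_1=\Theta_1$, while $N_m=(1+ca^2)\Theta_1$ for $2\leq m\leq g$, and $h_m=(1+ba^{2m})\Theta_1$ for $1\leq m\leq g$.
The solution of \eqref{eq:A} for $1\leq m\leq g$ is
\[A_m=\bigl((1+ca^2)(1+\eps)+(1+c\eps)ba^{2m+2}\bigr)\Theta_1 .\]
So \eqref{eq:main} is $\Theta_1$ times \eqref{eq:rational}.

For (3), the bracket in \eqref{eq:main} is a polynomial in $u$ in each cohomological degree. So only $\Xi_g$ can prevent stability.
In a cancellation of type (a), both $|\mu|+\ell(\mu)$ and $g+i_g(\mu)$ are multiples of $p$. The number of points $n$ therefore satisfies $m+1\equiv n+g-1\pmod p$.
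For large $n$, all these cancellations occur if $p\nmid n+g-1$, and none occurs otherwise.
\end{proof}

\subsection*{Comparison with \texorpdfstring{\cite{BS} and \cite{IR}}{[BS] and [IR]}}
Setting $e=0$ in Corollary~\ref{cor:model} gives, up to duality, the description of Bianchi and Stavrou for a surface with one boundary component \cite[Theorem B]{BS}.
Lemma~\ref{lem:tor} is a version, in terms of tilting modules, of their computation of $\Ext$ groups and of their bound on odd torsion. Corollary~\ref{cor:main}(2) is the analogue of their base change formula for $g\leq p-2$.
For a closed surface one must also control the differential $e\delta$ and the term $ef$. These are the subjects of Proposition~\ref{prop:degen} and Lemma~\ref{lem:residual}.

Idrissi and Roca i Lucio leave open the full $p$-torsion of $\mathcal C_{2p}(\Sigma_1)$, and the first occurrence of $3$-torsion for the torus. The following example answers both questions.

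\begin{example}
Let $g=1$. For $p\geq5$ we have $Q_{1,p}=\Theta_1Q_{1,0}$. So the $p$-torsion of $H^\bullet(\mathcal C_{2p};\Z)$ is a single $\Z/p$, in degree $2p-1$.

For $p=3$ there is a correction, coming from the cancellations of type (b):
\[Q_{1,3}=\Theta_1\Bigl(Q_{1,0}-\frac{(b+b^2)a^6}{1-u^3}\Bigr).\]
It removes the $3$-torsion of $\mathcal C_6$, which accounts for the exception in \cite{IR}. The first $3$-torsion occurs for $n=7$. It is $\Z/3$, $(\Z/3)^2$ and $\Z/3$ in cohomological degrees $5$, $6$ and $7$.

For $n=6$, Theorem~\ref{thm:main} gives $H^k(\mathcal C_6;\Z)=\Z^{x_k}\oplus(\Z/2)^{y_k}$ with
\[\begin{array}{c|cccccccc}
k&0&1&2&3&4&5&6&7\\\hline
x_k&1&2&3&5&7&9&7&2\\
y_k&0&0&1&3&6&8&7&4
\end{array}\]
In particular $H^5(\mathcal C_6;\Z)=\Z^9\oplus(\Z/2)^8$. This agrees with Napolitano's computation \cite[Table 2]{Nap}, as quoted in \cite{IR}.
\end{example}

\end{document}
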